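\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\def\Z{{\bf Z}}
\def\C{{\bf C}}
\def\Q{{\bf Q}}
\def\R{{\bf R}}
\def\D{{\bf D}}
\def\M{{\sf M}}
\def\ZZ{{\mathcal Z}}
\def\Col{{\mathcal C}}
\def\affW{\widehat{W}}
\def\la{{\boldsymbol\lambda}}
\def\kb{{\boldsymbol k}}
\def\lb{{\boldsymbol l}}
\def\jb{{\boldsymbol j}}
\def\rk{{\mathrm{rk}}}
\def\Eu{{\mathrm{Eu}}}
\def\wt{{\mathrm{wt}}}
\def\ep{\varepsilon}
\def\bra{\langle}
\def\ket{\rangle}
\def\finex{\hfill$\diamond$}

\begin{document}

\title{\bf Characteristic cycles of affine Schubert varieties of type $A$ and canonical bases of Fock spaces}
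\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the characteristic cycles of the standard sheaves and of the intersection cohomology sheaves on the affine flag variety of $GL_r$, for every $r$. The multiplicities for a standard sheaf are given by a closed formula, a finite sum over multipartitions and binary forests. To prove it we identify each multiplicity with the number of solutions of a system of Bethe equations on a cylinder. We deduce the local Euler obstructions of all affine Schubert varieties of type $A$, and the microlocal expansion of the canonical bases of higher-level Fock spaces.
\end{abstract}

\section{Introduction}

In \cite{U} Uglov constructed canonical bases of the $q$-deformed Fock spaces of arbitrary level. He expressed their coefficients through Kazhdan--Lusztig polynomials of type $A^{(1)}_{r-1}$, that is, through the stalks of intersection cohomology sheaves on the affine flag variety of $GL_r$. Besides its stalks, such a sheaf has a second basic numerical invariant, its characteristic cycle. This is a combination of conormal varieties, and its coefficients are called microlocal multiplicities. The stalks are computed by the Kazhdan--Lusztig algorithm. That algorithm does not give the microlocal multiplicities.

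The problem of computing them goes back to Kazhdan and Lusztig \cite{KL}, who conjectured that for the finite flag variety of $GL_r$ the cycles are irreducible. This is true for Grassmannians \cite{BFL}, but Kashiwara and Saito \cite{KSa} found a counterexample for $r=8$; see also \cite{W}. The multiplicities bound the decomposition numbers of perverse sheaves in every characteristic \cite{VW}, so one cannot expect them to be simple. They have been found in small rank \cite{KT}, for Hermitian symmetric spaces \cite{BF}, and for families with good resolutions (a recent instance is \cite{GJL}). In the affine case, Evens and Mirkovi\'c \cite{EM} computed them for the spherical Schubert varieties of the affine Grassmannian. We know of no published formula for general affine Schubert varieties.

Here we solve the problem for the full affine flag variety of $GL_r$, and hence for all its partial flag varieties. Theorem \ref{t:MAIN} gives the multiplicities $c_{x,w}$ for the standard sheaves as an explicit finite sum, read off the matrices of the affine permutations $x$ and $w$. The multiplicities for the intersection cohomology sheaves follow on multiplying by the Kazhdan--Lusztig matrix, and the local Euler obstructions on inverting a unitriangular matrix.

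The proof has three steps. Following Ginzburg \cite{G}, we write the characteristic cycle of a standard sheaf as a limit of twisted conormal bundles. We then attach to each conormal vector a matrix-valued rational function of an auxiliary variable. The zeros of its solid minors satisfy Bethe equations, and $c_{x,w}$ turns out to be the number of solutions that collapse to the origin. Finally we count these solutions by means of valuations.

Several ingredients are borrowed. The passage from nilpotent operators to rational matrix functions is in the spirit of Mirkovi\'c and Vybornov \cite{MV}. Our minors form a seed of one of the cluster algebras of \cite{GLS}, and the idea of counting rational curves in a cluster variety was suggested by the work of Keel and Yu \cite{KY}. Sums over trees of the kind that we obtain occur in the theory of scattering diagrams, theta functions and attractor flows \cite{GPS,Ma,AP,AB}, and the last step is an instance of tropical elimination \cite{ST}. We prove what we need of this directly. The method is specific to type $A$, and we make no claim about other types.

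Section 2 contains the definitions and the statement of the formula. In Section 3 we reduce it to the Bethe equations, and in Section 4 we count their solutions. Section 5 returns to the canonical bases of \cite{U}, and Section 6 gives examples.

\section{Characteristic cycles and forests}

\subsection{Definitions}

Fix $r\geq 2$. The {\em depth} of a position $(i,j)\in\Z^2$ is $j-i$. Let $\M$ be the ring of complex $\Z\times\Z$ matrices with $g_{i+r,j+r}=g_{ij}$ whose non-zero entries have depth bounded below. Let $\M_k$ consist of the matrices supported in depth $\geq k$. Then $\M\cong{\rm Mat}_r(\C((t)))$, where $t$ is the central matrix with ones at the positions $(j-r,j)$. The group $I=\M_0^\times$ is the Iwahori subgroup, and $\M^\times/I$ is the affine flag variety.

The extended affine Weyl group $\affW$ consists of the bijections $w$ of $\Z$ with $w(j+r)=w(j)+r$. We identify $w$ with the matrix having ones at the positions $(w(j),j)$, and call these positions the {\em dots} of $w$. Let $C_w=IwI/I$ be the Schubert cell, of dimension $l(w)$, and let $X_w$ be its closure.

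Embed $X_w$ locally in a manifold, and for $x\leq w$ let $\Lambda_x$ be the closure of the conormal bundle of $C_x$. The standard sheaf is the extension by zero $j_{w!}\C[l(w)]$ from $C_w$. Write
\[
CC(j_{w!}\C[l(w)])=\sum_{x\leq w}c_{x,w}[\Lambda_x],\qquad CC(IC(X_w))=\sum_{x\leq w}m_{x,w}[\Lambda_x].
\]
The coefficients are non-negative integers. Let $\Eu_{y,x}$ be the value on $C_y$ of the local Euler obstruction of $X_x$, and let $P_{y,w}$ be the Kazhdan--Lusztig polynomial. Kashiwara's index theorem and the additivity of $CC$ give
\begin{equation}\label{e:EUM}
\sum_x(-1)^{l(w)-l(x)}\Eu_{y,x}\,c_{x,w}=\delta_{y,w},\qquad
m_{x,w}=\sum_y(-1)^{l(w)-l(y)}c_{x,y}\,P_{y,w}(1).
\end{equation}
So all these numbers are independent of the embedding, are unchanged by smooth pull-back, and are known once the $c_{x,w}$ are.

\subsection{The formula}\label{ss:FORMULA}

A {\em colour} is an element of the cylinder $\Z^2/\Z(r,r)$. Put $E=\{(1,0),(0,-1),(-1,1)\}$, and define a skew-symmetric form on colours by
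\[
\bra u,v\ket=\sharp\{e\in E\mid v=u+e\}-\sharp\{e\in E\mid u=v+e\}.
\]
For $y\in\affW$ and $1\leq j\leq r$, let $v$ be the colour of the dot $(y(j),j)$, and put
\[
p_{y,j}(u)=\delta_{u,v}-\delta_{u,v+(1,-1)},\qquad p_y=\textstyle\sum_{j}p_{y,j}.
\]
The {\em quadrant} of $(i,j)$ is the set of $(i',j')$ with $i'\geq i$ and $j'\leq j$. Let $\rk_y(u)$ be the number of dots of $y$ in the quadrant of $u$. Let $\rk_{y,j}(u)$ count only those in columns congruent to $j$ modulo $r$. Inclusion--exclusion on quadrants gives
\begin{equation}\label{e:DOT}
\sum_v\bra u,v\ket\,\rk_{y,j}(v)=-p_{y,j}(u).
\end{equation}

From now on fix $x\leq w$, and put $d=\rk_w-\rk_x$ and $p_j=p_{w,j}$. The function $d$ on colours is non-negative \cite[\S8.3]{BB} and has finite support (see Section \ref{ss:MODEL}). By (\ref{e:DOT}),
\begin{equation}\label{e:DEG}
p_w(u)+\sum_v\bra u,v\ket\, d(v)=p_x(u).
\end{equation}

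Let $\la=(\lambda^{(u)})$ be a multipartition with $|\lambda^{(u)}|=d(u)$ for every colour $u$. Number its parts $1,\dots,m$ in any way, and let $u_i$ and $k_i$ be the colour and the size of the $i$th part. Denote the $r$ periodic families of dots of $w$ by $\bar1,\dots,\bar r$, according to their columns. Put
\[
B_{ii'}=k_ik_{i'}\bra u_i,u_{i'}\ket,\qquad B_{i\bar\jmath}=k_i\,p_j(u_i),\qquad \theta_i=-k_i\,p_x(u_i)+\ep^i .
\]

A {\em forest} on $\la$ is a set of $r$ rooted binary trees, without planar structure, whose leaves are $1,\dots,m,\bar1,\dots,\bar r$, each used once, such that every tree contains exactly one $\bar\jmath$. A tree may consist of $\bar\jmath$ alone. For an inner vertex $\alpha$, let $L_\alpha$ and $R_\alpha$ be the sets of leaves of its two branches, named so that $L_\alpha$ contains no $\bar\jmath$. The {\em weight} of a forest ${\cal F}$ is
\[
\wt({\cal F})=\prod_\alpha\Bigl|\sum_{i\in L_\alpha,\;i'\in R_\alpha}B_{ii'}\Bigr| .
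\]
Write $i\wedge i'$ for the nearest common ancestor of two leaves. Consider the following linear system for a function $\nu$ on the $m$ inner vertices, where $i'$ runs over the other leaves of the tree containing $i$:
\begin{equation}\label{e:LIN}
\sum_{i'}B_{ii'}\,\nu(i\wedge i')=\theta_i\qquad(i=1,\dots,m).
\end{equation}
The sum of these equations over $i\in L_\alpha$ involves only $\alpha$ and its ancestors, and the indicator vectors of the sets $L_\alpha$ form a basis of $\Z^m$. So the system is triangular after a unimodular change, and its determinant is $\pm\wt({\cal F})$.

\begin{definition}{\rm
A forest is {\em admissible} if its weight is non-zero and, for all small $\ep>0$, the solution of (\ref{e:LIN}) is positive and strictly increases away from the roots.}
\end{definition}

As usual, $\ell(\lambda)$ is the number of parts of a partition $\lambda$, and $z_\lambda$ is the order of the centralizer of a permutation of cycle type $\lambda$.

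\begin{theorem}\label{t:MAIN}
For all $x\leq w$ in $\affW$,
\[
c_{x,w}=\sum_{\la}\;\prod_u\frac{(-1)^{d(u)-\ell(\lambda^{(u)})}}{z_{\lambda^{(u)}}}\cdot\frac1{k_1\cdots k_m}\sum_{{\cal F}}\wt({\cal F}),
\]
where ${\cal F}$ runs over the admissible forests on $\la$. The multiplicities $m_{x,w}$ and the Euler obstructions $\Eu_{x,w}$ are then given by {\rm(\ref{e:EUM})}.
\end{theorem}

The proof occupies Sections 3 and 4.

\section{Conormal varieties and Bethe equations}

\subsection{A finite-dimensional model}\label{ss:MODEL}

Multiplying $x$ and $w$ by a power of $t$ translates all dots and changes neither side of the theorem. We may therefore assume that the dots of every $y\leq w$ have depth in an interval $[K,L]$ with $K\geq2r$ and $2K>L$. For $g\in IyI$ we then have $g\in\M_K$ and $g^{-1}\in\M_{-L}$, so that
\begin{equation}\label{e:TRUNC}
\M_{L+1}\subset g\M_1\cap\M_1g,\qquad g\M_0g\subset\M_{L+1}.
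\end{equation}
The number $\rk_y(i,j)-\sharp\{\text{dots }(i',j')\text{ of }y\mid i'<i,\ j'>j\}$ depends only on the component of $\affW$ containing $y$. The subtracted term vanishes when $j-i\geq L-1$. Hence $d$ is supported in depths $K,\dots,L-2$.

Let $Y=\M_1/\M_{L+1}$. It has coordinates $y_u$ indexed by the set $\Col$ of colours of depth $1,\dots,L$. Let $O_y\subset Y$ be the image of $IyI$, and let $Y_w=\bigsqcup_{y\leq w}O_y$. By (\ref{e:TRUNC}), every lift of a point of $O_y$ lies in $IyI$. The set $Y_w$ is open in the closure of $O_w$: it is the locus where the determinant of the lift by zeros has the same order in $t$ as $\det w$. The map $Y_w\to X_w$ is smooth and surjective. Indeed, for large $N$ the variety $\bigsqcup_{y\leq w}IyI/(1+\M_N)$ is a principal bundle over $X_w$ and an affine bundle over $Y_w$.

Fix distinct complex numbers $a_1,\dots,a_r$, and let $a$ be the periodic diagonal matrix with these entries. For $y\leq w$ and $s\in\C$ put
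\[
Z_{y,s}=\{(g,h)\in O_y\times Y\mid g^{-1}h\in sa+\M_1,\ \ hg^{-1}\in\M_0\}.
\]
By (\ref{e:TRUNC}) these conditions do not depend on the lifts. The variety $Z_{y,s}$ is an $I\times I$-equivariant affine bundle over $O_y$. Its dimension is
\[
D=\dim\frac{\M_0y+y\M_0}{\M_{L+1}}+\dim\frac{\M_1y\cap y\M_1}{\M_{L+1}}=\sum\bigl(2(L-\delta)+1\bigr),
\]
where $\delta$ runs over the depths of the $r$ families of dots of $y$. This is independent of $y$. A dot of depth $\delta$ lies in $L-\delta+1$ quadrants of depth $L$ and in $L-\delta$ quadrants of depth $L-1$. Therefore
\begin{equation}\label{e:DIM}
D=\sum_{u\text{ of depth }L-1\text{ or }L}\rk_y(u).
\end{equation}
Let $\ZZ$ be the closure of $\bigcup_{s\neq0}\{s\}\times Z_{w,s}$ in $\C\times Y_w\times Y$.

\begin{lemma}\label{l:LIMIT}
For $s\neq0$ the variety $Z_{w,s}$ is closed in $Y_w\times Y$ and is the fibre of $\ZZ$ over $s$. The divisor of $s$ on $\ZZ$ is $\sum_yc_{y,w}[\overline{Z_{y,0}}]$.
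\end{lemma}

\begin{proof}
This is a variant of \cite[Theorem 3.2]{G}. Write $g\in IwI$ as $nw\eta n'$, with $n,n'\in1+\M_1$ and $\eta$ diagonal. The entries $\eta_1,\dots,\eta_r$ are invertible functions on $O_w$. Put $\omega=\sum a_j\,d\log\eta_j$.

Pull a Bott--Samelson resolution of $X_w$ back to $Y_w$. We get a smooth variety $\widetilde Y$, proper over $Y_w$, in which the complement of $O_w$ is a divisor with normal crossings. The identity
\[
\begin{pmatrix}1&0\\f&1\end{pmatrix}=\begin{pmatrix}1&f^{-1}\\0&1\end{pmatrix}\begin{pmatrix}0&-f^{-1}\\f&0\end{pmatrix}\begin{pmatrix}1&f^{-1}\\0&1\end{pmatrix}
\]
shows that along each component of this divisor one $\eta_i$ has a simple zero, another $\eta_j$ has a simple pole, and the rest are units. So $\omega$ has logarithmic poles with non-zero residues. In suitable coordinates near a point of the divisor, $\omega=\sum_{k\leq n}\rho_k\,d\log f_k$ with all $\rho_k\neq0$. The graph of $s\omega$ is then given by $f_k\xi_k=s\rho_k$ for $k\leq n$ and $\xi_k=0$ for $k>n$. Thus these graphs form a closed family over $s\neq0$. Their limit is the sum of the conormal bundles of all the closed strata, which is the characteristic cycle of the standard sheaf of $O_w$ in $\widetilde Y$.

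Now take the direct image in an open subset of $Y$ in which $Y_w$ is closed. Direct image of Lagrangian cycles is a refined pull-back followed by a proper push-forward. It commutes with $CC$ \cite[\S9.4]{KSc} and with specialization \cite[Ch.~10, 11]{F}. Hence the varieties
\[
\Lambda^s=\{(g,\xi)\in O_w\times Y^*\mid \xi|_{T_gO_w}=s\omega\}
\]
form a closed family over $s\neq0$, and the conormal variety of $O_y$ occurs in their limit with multiplicity $c_{y,w}$.

Identify $Y^*$ with $\M_{-L}/\M_0$ by the pairing $\sum_{i=1}^r(\xi g)_{ii}$. The condition defining $\Lambda^s$ becomes $\xi g\in sa+\M_1$, $g\xi\in\M_0$. For $s=0$ and $g\in O_y$ the same condition defines the conormal bundle of $O_y$. Lifting $g$ by zeros, consider the map of vector bundles $Y_w\times Y^*\to Y_w\times Y$ given by $\xi\mapsto h=g\xi g$. Its kernel $g^{-1}\M_{L+1}g^{-1}/\M_0$ has constant dimension, and its image contains every $Z_{y,s}$. The preimage of $Z_{w,s}$ is $\Lambda^s$, and the preimage of $Z_{y,0}$ is the conormal bundle of $O_y$. The lemma follows.
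\end{proof}

\subsection{Solid minors}

For $u=(i,j)\in\Col$ of depth $n$, put $k=\lceil n/2\rceil$ and
\[
\Delta_u=\det(y_{i+\alpha,\,j-\beta})_{0\leq\alpha,\beta<k},
\]
where entries of depth $\leq0$ are zero. Put $\Delta_u=1$ in depths $0$ and $-1$. Let $\Phi$ be the product of the $\Delta_u$ of depths $L-1$ and $L$. For $u\in\Col$ of depth $\leq L-2$ put
\[
\Pi_u^\pm=\prod_{e\in E}\Delta_{u\pm e},\qquad\text{so that}\qquad \Pi_u^+/\Pi_u^-=\prod_v\Delta_v^{\bra u,v\ket}.
\]

\begin{lemma}\label{l:MINORS}
{\rm(i)} The $\Delta_u$, $u\in\Col$, are irreducible and pairwise coprime. Each $y_u$ is a Laurent polynomial in them, and $\det(\partial\log\Delta_u/\partial y_v)=1/\Phi$.

\noindent{\rm(ii)} If $u$ has depth $\leq L-2$, then $\Delta_u$ divides $\Pi_u^++\Pi_u^-$.

\noindent{\rm(iii)} Let $u$ be as in {\rm(ii)}, and let $\gamma$ be a $Y$-valued meromorphic germ at a point $\zeta$. Suppose that $\Delta_v(\gamma)$ is a unit for $v\neq u$, that $\Delta_u(\gamma)$ has a simple zero, and that $(\Pi_u^++\Pi_u^-)(\gamma)$ vanishes at $\zeta$. Then $\gamma$ is holomorphic.
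\end{lemma}

\begin{proof}
(i) Let $u^-=u+(1,-1)$. Then $\Delta_u-y_u\Delta_{u^-}$ is a polynomial in variables of smaller depth than $u$. This gives the Laurent property and the Jacobian. For irreducibility it is enough, by induction, to see that $\Delta_{u^-}$ does not divide $\Delta_u$ when $k\geq2$. Set the variables of depth $n-k+1$ equal to $1$ and all others equal to $0$. Then $\Delta_u=\pm1$ and $\Delta_{u^-}=0$. Different minors have different deepest variables, so they are coprime.

(ii) Let $[\alpha,\beta]_k$ be the determinant of size $k$ formed in the same way from the corner $(i+\alpha,j-\beta)$, so that $\Delta_u=[0,0]_k$. We use Dodgson's identity
\[
[\alpha,\beta]_{k+1}[\alpha+1,\beta+1]_{k-1}=[\alpha,\beta]_k[\alpha+1,\beta+1]_k-[\alpha+1,\beta]_k[\alpha,\beta+1]_k
\]
and compute modulo $\Delta_u$. If $n=2k-1$, then
\begin{align*}
\Pi_u^+&=[1,0]_{k-1}[0,1]_{k-1}[-1,-1]_{k+1}\equiv[1,1]_{k-1}[0,0]_{k-1}[-1,-1]_{k+1}\\
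&\equiv-[1,1]_{k-1}[-1,0]_k[0,-1]_k=-\Pi_u^-.
\end{align*}
If $n=2k$, then
\begin{align*}
\Pi_u^+&=[1,0]_k[0,1]_k[-1,-1]_{k+1}\equiv-[1,1]_{k-1}[0,0]_{k+1}[-1,-1]_{k+1}\\
&\equiv-[1,1]_{k-1}[-1,0]_{k+1}[0,-1]_{k+1}=-\Pi_u^-.
\end{align*}

(iii) Let $V\subset Y$ be the affine open set where $\Delta_v\neq0$ for all $v\neq u$. Let $V'$ be the variety with invertible coordinates $\Delta_v$ $(v\neq u)$ and two more coordinates $\Delta_u,\Delta'$, subject to $\Delta_u\Delta'=\Pi_u^++\Pi_u^-$. The right side is linear in $\Delta_{u+(-1,1)}$ with an invertible coefficient. So $V'$ is smooth, its divisor $\Delta_u=0$ is irreducible, and $\bigwedge_vd\log\Delta_v$ is a nowhere vanishing regular form on it.

By (i) and (ii) there is a birational morphism $V\to V'$, and it pulls this form back to $\Phi^{-1}\bigwedge_vdy_v$. It is therefore \'etale, hence an open embedding. As $V$ is affine, its complement is empty or a divisor, and it lies in $\{\Delta_u=0\}$. But $\Delta_u$ has zeros on $V$, by (i). So $V=V'$. The hypotheses say that $\gamma$ is a holomorphic germ in $V'$.
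\end{proof}

\subsection{Transfer functions}

To $(g,h)\in Z_{y,s}$ we attach $A=g^{-1}h$, $A'=hg^{-1}$ and the $Y$-valued rational function
\[
T(z)=g(z-A)^{-1}=\sum_{k\geq0}gA^kz^{-k-1}\bmod\M_{L+1}.
\]
It does not depend on the lifts. Indeed, for other lifts $g_1$ and $h_1=g_1A_1$ we have $A'g_1\equiv g_1A_1$, whence $gA^k=A'^kg\equiv A'^kg_1\equiv g_1A_1^k$. Its poles are among the points $sa_j$, and its first two coefficients are $g$ and $h$. Put
\[
P^y_u(z)=\prod_{j=1}^r(z-sa_j)^{\rk_{y,j}(u)}.
\]

\begin{lemma}\label{l:POLES}
If $R$ is a holomorphic $Y$-valued function, then $P_u^y\,\Delta_u(T+R)$ is holomorphic. For general $(g,h)\in Z_{y,s}$ and a general value $R(sa_j)$, it does not vanish at $sa_j$.
\end{lemma}

\begin{proof}
Let $u=(i,j)$, and let $k$ be the size of $\Delta_u$. Let $F_j$ be the space of column vectors supported in rows $\leq j$, and let $e_j$ be the standard vectors. Since $gA=A'g$, the matrix $A$ induces an operator $A_u$ on $V_u=F_j/(F_j\cap g^{-1}F_{i-1})$. Moving $g$ to $y$ by $I\times I$, we see that $A_u$ has characteristic polynomial $P^y_u$. Let ${\sf B}:\C^k\to V_u$ be given by $e_j,\dots,e_{j-k+1}$, and let ${\sf C}:V_u\to\C^k$ be given by the rows $i,\dots,i+k-1$ of $g$. The block of $T$ entering $\Delta_u$ is ${\sf C}(z-A_u)^{-1}{\sf B}$. If $R_u$ is the corresponding block of $R$, then
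\begin{equation}\label{e:BLOCK}
P_u^y\,\Delta_u(T+R)=\det\begin{pmatrix}z-A_u&-{\sf B}\\{\sf C}&R_u\end{pmatrix}.
\end{equation}
This proves the first claim.

Since $Z_{y,s}$ is irreducible, the second claim needs only one example for each $u$ and each $z_0\in\{sa_1,\dots,sa_r\}$. We may assume $V_u\neq0$. Then $u$ has depth at least $K$, so $k\geq r$. Start with $g=y$ and $A=sa+t$. The space $V_u$ has a basis indexed by the dots in the quadrant, and $t$ translates these dots by $(-r,-r)$. So the cokernel of $z_0-A_u$ is spanned by $e_j,\dots,e_{j-r+1}$, and the rows $i,\dots,i+r-1$ span the dual of its kernel. Let $n\leq r$ be the corank. After acting by a general element of $I\times I$, the first $n$ of these vectors, and the first $n$ of these rows, form bases.

At $z_0$ the determinant (\ref{e:BLOCK}) is a polynomial of degree at most $k-n$ in $R(z_0)$. Its part of degree $k-n$ is a linear combination of minors of $R_u$. By our choice, the minor $\Delta_{u+n(1,-1)}(R)$ occurs with a non-zero coefficient. Give each variable its depth as weight. Then this minor is non-zero and has smaller weight than all the others, so it cannot cancel.
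\end{proof}

Let ${\cal O}$ be the ring of holomorphic germs along the finite set $\{sa_1,\dots,sa_r\}$. For a closed disc $\D$ about $0$, let $H$ be the Banach algebra of functions that are continuous on $\D$ and holomorphic inside.

\begin{lemma}\label{l:INDEX}
Suppose that the functions $G_u=P_u^y\,\Delta_u(T+R)$ are units of ${\cal O}$ at a point $(g,h,R)$. Then the differential of $(\log G_u)_{u\in\Col}$ is an isomorphism
\[
T_{(g,h)}Z_{y,s}\oplus(Y\otimes{\cal O})\longrightarrow{\cal O}^{\Col}.
\]
The same holds with $H$ in place of ${\cal O}$, if the points $sa_j$ lie inside $\D$.
\end{lemma}

\begin{proof}
The map sending a tangent vector to $\delta T+\delta R$ is injective, because the polar part $\delta T$ determines $(\delta g,\delta h)$. The differential is the composite of this map with the matrix $J=(\partial\log\Delta_u/\partial y_v)(T+R)$, so it is injective too. By Lemma \ref{l:MINORS}(i) and (\ref{e:DIM}), $\det J=\Phi(T+R)^{-1}$ has exactly $D$ zeros. Hence the image of $Y\otimes{\cal O}$ has codimension $D=\dim Z_{y,s}$, and the differential is onto. The proof for $H$ is identical.
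\end{proof}

\subsection{The Bethe equations}

For a multipartition $\la$ as in Section \ref{ss:FORMULA}, put
\begin{equation}\label{e:F}
F_i(s,\zeta)=\prod_{j}(\zeta_i-sa_j)^{p_j(u_i)}\prod_{i'\neq i}(\zeta_i-\zeta_{i'})^{k_{i'}\bra u_i,u_{i'}\ket}\qquad(i=1,\dots,m).
\end{equation}
Given units $\kappa_u\in H$, for $u$ in the support of $d$, consider the system
\begin{equation}\label{e:BETHE}
\kappa_{u_i}(\zeta_i)\,F_i(s,\zeta)=1,\qquad|\zeta_i|<\rho\qquad(i=1,\dots,m).
\end{equation}
A solution is {\em proper} if the $\zeta_i$ are distinct from each other and from the $sa_j$. It is {\em simple} if the Jacobian with respect to $\zeta$ is non-zero. Let $1^d$ be the multipartition all of whose parts are $1$.

\begin{proposition}\label{p:BETHE}
There are a disc $\D$ and units $\kappa^0_u\in H$, with $(\kappa^0_u(0))$ outside any prescribed proper subvariety, having the following property. Let $\rho$ be sufficiently small. Then for all sufficiently small $s\neq0$, and all $\kappa$ in a dense open subset of a neighbourhood of $\kappa^0$, the system {\rm(\ref{e:BETHE})} for $\la=1^d$ has exactly $c_{x,w}\prod_ud(u)!$ proper solutions, provided that its proper solutions are all simple.
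\end{proposition}

\begin{proof}
{\em Step 1: a map of degree $c_{x,w}$.} Choose $b_0\in Z_{x,0}$ outside the closures of the other $Z_{y,0}$, and a constant $R_0$, such that the functions $\phi^0_u=z^{\rk_x(u)}\Delta_u(T_0+R_0)$ do not vanish at $0$. This is possible by Lemma \ref{l:POLES}. Choose $\D$ so small that the $\phi_u^0$ are units of $H$.

Let $(b,R)$ be a point of $(\ZZ\cup Z_{x,0})\times(Y\otimes H)$ near $(b_0,R_0)$. By Lemma \ref{l:POLES} the function $P_u^w\Delta_u(T+R)$ belongs to $H$, and it is close to $z^{d(u)}\phi_u^0$. Hence
\begin{equation}\label{e:WEIER}
\Delta_u(T+R)=\phi_u\,Q_u/P^w_u,
\end{equation}
where $\phi_u$ is a unit and $Q_u$ is a monic polynomial of degree $d(u)$ with roots near $0$. Both depend holomorphically on $(b,R)$. By Lemma \ref{l:INDEX}, the restriction of $\phi=(\phi_u)$ to $Z_{x,0}\times(Y\otimes H)$ is a local isomorphism. Put
\[
\kappa_u=-\prod_v\phi_v^{\bra u,v\ket}.
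\]
The deepest factor of $\kappa_u$ is $\phi_{u+(-1,1)}$, with exponent $1$, so the map $\phi\mapsto\kappa$ is open. After moving $(b_0,R_0)$ slightly, we may thus assume that $\kappa^0(0)$ avoids the prescribed subvariety.

The derivative of $\log\phi$ with respect to $R$ is injective, and its image has a complement of dimension $D$. Apply the implicit function theorem with $b$ as a parameter. The equation $\phi(b,R)=\phi$ becomes
\[
R=R(b,\phi),\qquad\pi(b,\phi)=0,
\]
where $\pi$ takes values in $\C^D$ and $\pi(\cdot,\phi^0)$ is a system of local coordinates on $Z_{x,0}$. By Lemma \ref{l:LIMIT}, the map $(s,\pi(\cdot,\phi^0)):\ZZ\to\C^{D+1}$ has local degree $c_{x,w}$ at $b_0$. So for small $s\neq0$ and $\phi$ near $\phi^0$, the set
\[
{\cal S}(s,\phi)=\{(b,R)\in Z_{w,s}\times(Y\otimes H)\text{ near }(b_0,R_0)\mid\phi(b,R)=\phi\}
\]
has $c_{x,w}$ points, counted with multiplicity. These points tend to $(b_0,R_0)$ as $(s,\phi)\to(0,\phi^0)$.

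{\em Step 2: from ${\cal S}$ to solutions.} Fix $s$. Call $(b,R)$ {\em good} if $\prod_uQ_u\prod_j(z-sa_j)$ has no multiple root. Good points form a dense open set. Indeed, Lemma \ref{l:POLES} deals with the points $sa_j$. Elsewhere, a general constant translate of the curve $T+R$ meets the reduced divisor $\prod_u\Delta_u=0$ only at smooth points, and transversally.

The $\phi$ at which the cardinality of ${\cal S}(s,\phi)$ is locally maximal form a dense open set, over which these fibres form a finite covering. So for $\phi$ in a smaller dense open set all points of ${\cal S}(s,\phi)$ are good. At a good point, (\ref{e:WEIER}) and (\ref{e:DOT}) give
\begin{equation}\label{e:X}
-\frac{\Pi_u^+}{\Pi_u^-}(T+R)=\kappa_u(z)\prod_j(z-sa_j)^{p_j(u)}\prod_vQ_v(z)^{\bra u,v\ket}.
\end{equation}
By Lemma \ref{l:MINORS}(ii), the roots of the $Q_u$ therefore form a proper solution of (\ref{e:BETHE}) for $1^d$. Together with $\phi$ they determine $T+R$, and hence $(b,R)$. The same is true for first-order deformations. So if the solution is simple, the point has multiplicity one.

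{\em Step 3: from solutions to ${\cal S}$.} Given a proper solution, form the polynomials $Q_u$ and define a meromorphic function $\gamma$ by $\Delta_u(\gamma)=\phi_uQ_u/P_u^w$. By the computation (\ref{e:X}) and Lemma \ref{l:MINORS}(iii), $\gamma$ has no pole at the $\zeta_i$. Write $\gamma=T+R$, where $T$ is the sum of the polar parts at the points $sa_j$ and $R\in Y\otimes H$.

By Lemma \ref{l:MINORS}(i), $T$ is a regular function of the jets, of some fixed order, of the units $\phi_uQ_u$ at the points $sa_j$. The space of such jets is irreducible. By Lemmas \ref{l:POLES} and \ref{l:INDEX}, the jets arising from points of $Z_{w,s}$ and polynomial $R$ are dense in it. Therefore $T$ is a limit of transfer functions of points of $Z_{w,s}$.

If $\rho$ is small, then $\gamma$ is close to $T_0+R_0$ on the boundary of $\D$. So the pair $b$ formed by the first two coefficients of $T$ at infinity is close to $b_0$. It lies in the closure of $Z_{w,s}$, and $Y_w$ is open in $\overline{O_w}$. Hence $b\in Z_{w,s}$ by Lemma \ref{l:LIMIT}, and $T$ is its transfer function. Finally $R$ is close to $R_0$, so $(b,R)\in{\cal S}(s,\phi)$.

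Thus the points of ${\cal S}(s,\phi)$ correspond to the proper solutions, taken up to permutations of the roots of each colour.
\end{proof}

\section{Counting the solutions}

\subsection{Collisions}

The next lemma restricts the ways in which a group of variables can collide. It uses only the skew-symmetry of $\bra\,,\ket$. Let $S$ be a non-empty set of parts. Define $F_i$, for $i\in S$, by (\ref{e:F}), where now $i'$ runs over $S$ and $(a_j,p_j)$ is an arbitrary finite family of numbers and integer-valued functions. Let ${\bf T}$ be the torus with one coordinate $f_u$ for each colour occurring in $S$. Call $f\in{\bf T}$ a {\em collision value} if there is a sequence of points $(s,\zeta)$ along which
\[
\zeta\to0,\qquad s/\max_i|\zeta_i|\to0,\qquad F_i\to f_{u_i}\quad(i\in S).
\]

\begin{lemma}\label{l:COLLISION}
{\rm(i)} The collision values lie in a proper subvariety of ${\bf T}$.

\noindent{\rm(ii)} If the family $(a_j,p_j)$ is empty and $S$ has at least two colours, they lie in a subvariety of codimension at least two.
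\end{lemma}

\begin{proof}
We may treat separately the sequences with $s/\zeta_{i_0}\to0$, for each $i_0$. Take the closure of the image of $(s,\zeta)\mapsto(s/\zeta_{i_0},\zeta,F)$. Let $W$ be an irreducible component of the set of $f$ such that $(0,0,(f_{u_i}))$ lies in this closure.

Choose a valuation of $\C(s,\zeta)$ centred at $W$. On its residue field, which contains $\C(W)$, choose a valuation giving linearly independent values to $\dim W$ of the functions $f_u$. Let $\nu$ be the composite valuation. Its value group has a convex subgroup $G_0$ such that $\nu(\zeta_i)>G_0$, $\nu(s)>\nu(\zeta_{i_0})$ and $\nu(F_i)\in G_0$. Moreover, $\nu(F_i)$ depends only on $u_i$. For $S'\subset S$, let $e(S')=\sum_{i\in S'}k_i[u_i]$ in the free abelian group on the colours of $S$. Then $\sum_{i\in S'}k_i\nu(F_i)=\vartheta(e(S'))$, where $\vartheta$ is a homomorphism to $G_0$ whose kernel has rank at most ${\rm codim}\,W$. In the product $\prod_{i\in S'}F_i^{k_i}$, the factors $\zeta_i-\zeta_{i'}$ with $i,i'\in S'$ cancel up to sign.

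(i) Let $\nu_0=\nu(\zeta_{i_1})$ be the least of the $\nu(\zeta_i)$, and let $S'=\{i\mid\nu(\zeta_i-\zeta_{i_1})>\nu_0\}$. All the remaining factors of the product have value $\nu_0$. So $\vartheta(e(S'))\in\Z\nu_0\cap G_0=0$. Since $e(S')\neq0$, we get ${\rm codim}\,W\geq1$.

(ii) Suppose that ${\rm codim}\,W=1$. We have $\vartheta(e(S))=0$, so the kernel of $\vartheta$ lies in $\Q e(S)$. The balls of $S$ for the ultrametric $\nu(\zeta_i-\zeta_{i'})$ form a tree. We show, descending this tree, that $e(S')\in\Q e(S)$ for every ball $S'$. Let $S=S_0\supset\dots\supset S_n$ be the balls strictly containing $S'$, and let $\nu_0,\dots,\nu_n$ be their radii. Then
\[
\vartheta(e(S'))=\sum_{k<n}\bra e(S'),e(S_k)-e(S_{k+1})\ket\,\nu_k+\bra e(S'),e(S_n)\ket\,\nu_n .
\]
By induction, the right side is $\bra e(S'),e(S)\ket$ times a positive rational combination of the $\nu_k$. Such a combination exceeds $G_0$, so both sides vanish, and the claim follows. Applied to single parts, it shows that $S$ has only one colour.
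\end{proof}

\subsection{Reduction to general constants}

For each $\la$, let $\Gamma_\la\subset\C\times\C^m\times(\C^\times)^m$ be the closure of the graph of $F=(F_1,\dots,F_m)$, with coordinates $(s,\zeta,f)$. It is irreducible of dimension $m+1$. Let $D(\la)$ be the multiplicity of the torus $\{s=0,\ \zeta=0\}$ in the divisor of $s$ on $\Gamma_\la$. It is zero if $\Gamma_\la$ does not contain this torus.

By Lemma \ref{l:COLLISION}(i), we can choose $\kappa^0$ in Proposition \ref{p:BETHE} so that $\kappa^0(0)^{-1}$ is not a collision value for any of the finitely many $\la$.

\begin{proposition}\label{p:DEGREE}
Let $\rho$ be sufficiently small, and then $s\neq0$ sufficiently small. There is a dense set of $\kappa$ near $\kappa^0$ such that the following holds for every $\la$. The system {\rm(\ref{e:BETHE})} has exactly $D(\la)$ solutions in which the $\zeta_i$ avoid the $sa_j$ and only variables of the same colour may coincide. All of them are simple.
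\end{proposition}

\begin{proof}
Put $f^0=(\kappa^0_{u_i}(0)^{-1})$ and $|\zeta|=\max|\zeta_i|$. By the choice of $\kappa^0$, for small $\rho$ there is a neighbourhood $U$ of $f^0$ such that $\Gamma_\la$ has no point with $s=0$, $0<|\zeta|\leq\rho$ and $f\in U$. Decrease $\rho$ so that $(\kappa^0_{u_i}(\zeta_i)^{-1})\in U$ for $|\zeta|\leq\rho$. Consider the map
\[
\Theta_\kappa:\Gamma_\la\cap\{|\zeta|<\rho\}\longrightarrow\C\times(\C^\times)^m,\qquad(s,\zeta,f)\mapsto\bigl(s,(\kappa_{u_i}(\zeta_i)f_i)\bigr).
\]
It is proper, hence finite, over a neighbourhood of $(0,1)$. This holds uniformly for $\kappa$ near the path $\kappa^0(\tau z)$, $0\leq\tau\leq1$, so the degree is constant. At $\tau=0$ the degree is the intersection number of the divisor of $s$ with $\{f=f^0\}$, which is $D(\la)$.

It remains to examine the fibre over $(s,1)$. Replace $\kappa_u$ by $\kappa_u\exp\psi_u$, where the $\psi_u$ are small general polynomials of degree $2(m+r)$. At a point of the fibre, divide the parts into groups according to the value of $\zeta_i$. Suppose that $n$ of the groups lie away from the $sa_j$. For a group $S$ at a point $z$, the factors of $F_i$ that involve other groups or other points $sa_j$ have a finite non-zero product $E_{u_i}$. This depends only on $u_i$ and on the positions of the groups. So $(\kappa_u(z)^{-1}E_u^{-1})_u$ is a collision value for $S$. Here the family in Lemma \ref{l:COLLISION} is $(0,p_j)$ if $z=sa_j$ and is empty otherwise; in both cases the variable $s$ of that lemma plays no role.

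The values and first derivatives of the $\psi_u$ at the positions of the groups can be prescribed independently. For fixed positions, each group therefore imposes at least one condition on $\psi$. If some group lies at a point $sa_j$ or has two colours, there are more than $n$ conditions. The positions depend on only $n$ parameters, so this does not happen for general $\psi$.

At the remaining points $F$ is regular and invertible, and $\Gamma_\la$ is its graph. The logarithmic Jacobian matrix of (\ref{e:BETHE}) is ${\rm diag}(\psi'_{u_i}(\zeta_i))$ plus a matrix independent of $\psi$. So its degeneracy is one further condition, and again this does not happen for general $\psi$. Every point of the fibre is thus a simple solution of the stated kind.
\end{proof}

Fix $\rho$, $s$ and $\kappa$ for which Propositions \ref{p:BETHE} and \ref{p:DEGREE} both apply, and let $N(\la)$ be the number of proper solutions of (\ref{e:BETHE}). When variables of the same colour coincide, the system becomes the one in which the corresponding parts are added. Therefore $D(\la)=\sum_\sigma N(\la/\sigma)$, where $\sigma$ runs over the set partitions of the parts into blocks of one colour, and $\la/\sigma$ is obtained by adding up each block.

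The M\"obius function of the partition lattice takes the value $\prod_{\beta\in\sigma}(-1)^{|\beta|-1}(|\beta|-1)!$ at $\sigma$. Its sum over the set partitions of type $\lambda\vdash n$ is $(-1)^{n-\ell(\lambda)}n!/z_\lambda$. So inversion and Proposition \ref{p:BETHE} give
\begin{equation}\label{e:MOB}
c_{x,w}=\frac{N(1^d)}{\prod_ud(u)!}=\sum_\la\;\prod_u\frac{(-1)^{d(u)-\ell(\lambda^{(u)})}}{z_{\lambda^{(u)}}}\;D(\la).
\end{equation}

\subsection{Proof of Theorem \ref{t:MAIN}}

By (\ref{e:MOB}), it remains to show that
\begin{equation}\label{e:TROP}
k_1\cdots k_m\,D(\la)=\sum_{{\cal F}\text{ admissible}}\wt({\cal F}).
\end{equation}
Order the group $G=\R[\ep]$ so that $\ep$ is positive and infinitesimal, and put $G_0=\ep\R[\ep]$. Let $\C((\tau^G))$ be the field of Hahn series, with valuation $\nu$. It is algebraically closed. Put $s=\tau$ and $f_i=\tau^{\ep^i/k_i}$. These elements are algebraically independent, and $\nu$ modulo $G_0$ restricts to the $s$-adic valuation of $\C(s,f)$. Hence $D(\la)$ is the number of solutions of $F(s,\zeta)=f$ in this field with all $\nu(\zeta_i)>G_0$.

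The same holds if the $f_i$ are multiplied by roots of unity. So the left side of (\ref{e:TROP}) counts the solutions of $F_i^{k_i}=f_i^{k_i}$ with $\nu(\zeta_i)>G_0$. Put $\zeta_i=s\xi_i$. By (\ref{e:DEG}), $F_i$ is homogeneous of degree $p_x(u_i)$, so the equations read
\begin{equation}\label{e:XI}
F_i(1,\xi)^{k_i}=\tau^{\theta_i}\qquad(i=1,\dots,m).
\end{equation}

We first show that every $\xi_i$ reduces to one of the $a_j$. Suppose that $\nu_0=\min\nu(\zeta_i)$ is less than $\nu(s)$. As in the proof of Lemma \ref{l:COLLISION}(i), some non-empty sum of distinct powers $\ep^i$ then lies in $\Z\nu_0$. This is impossible, since $\nu_0>G_0$. So all $\nu(\xi_i)\geq0$. Next suppose that the $\xi_i$ with $i\in S\neq\varnothing$, and no others, reduce to a number different from every $a_j$. The product of their equations gives $\sum_{i\in S}\theta_i=0$, which is also impossible.

Put $\xi_{\bar\jmath}=a_j$. The balls for the ultrametric $\nu(\xi_i-\xi_{i'})$ in the $r$ residue classes form $r$ rooted trees, each containing one $\bar\jmath$. Their radii are positive and strictly increase away from the roots. Taking valuations in (\ref{e:XI}) shows that the radii satisfy (\ref{e:LIN}). The $\theta_i$ are linearly independent over $\Q$, so there must be $m$ inner vertices and the system must be non-singular. Thus the trees are binary and form an admissible forest.

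Conversely, fix an admissible forest ${\cal F}$. Represent each leaf by itself, and each inner vertex $\alpha$ by the representative of its branch $R_\alpha$. Let $\eta_\alpha$ be the difference of the $\xi$'s at the representatives of the two branches of $\alpha$. The $\eta_\alpha$ are affine coordinates on the space of $\xi$. A point has the forest ${\cal F}$, with radii $\nu(\alpha)$, exactly when $\eta_\alpha=\tau^{\nu(\alpha)}\eta'_\alpha$ with units $\eta'_\alpha$.

For two leaves of one tree, $\xi_i-\xi_{i'}$ is $\pm\eta_{i\wedge i'}$ plus terms of greater valuation. For leaves of different trees it reduces to a non-zero constant. So after division by $\tau^{\theta_i}$, the system (\ref{e:XI}) reduces to a system of monomial equations in the $\eta'_\alpha$, whose matrix of exponents is the matrix of (\ref{e:LIN}). This system has $\wt({\cal F})$ solutions in $(\C^\times)^m$, all simple. By Hensel's lemma each of them lifts uniquely. This proves (\ref{e:TROP}) and the theorem. \hfill$\square$

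\section{Microlocal expansion of the canonical bases}

In this section we use the notation of \cite[\S3]{U}. The wedge space $\Lambda^r(a,b)$ is attached to two finite parabolic subgroups $W_a$ and $W_b$ of $\affW$. Its ordered wedges $u_\kb$ correspond to the elements $x_\kb$ that are shortest in $W_ax_\kb$ and longest in $x_\kb W_b$ \cite[Propositions 3.8 and 3.20]{U}. By \cite[Theorem 3.26 and Remark 3.27]{U}, the canonical basis at $q=1$ is
\[
G^-_\kb=\sum_\lb\ \sum_{v\in W_a}(-1)^{l(x_\kb)-l(vx_\lb)}P_{vx_\lb,\,x_\kb}(1)\;u_\lb .
\]
Every vector of the corresponding canonical basis of a Fock space, of any level and charge, is computed in such a wedge space with $r$ large \cite[\S4.4]{U}. Define the {\em conormal basis} by
\[
E_\kb=\sum_\lb\ \sum_{v\in W_a}(-1)^{l(x_\kb)-l(vx_\lb)}\Eu_{vx_\lb,\,x_\kb}\;u_\lb .
\]

\begin{corollary}
At $q=1$ we have $G^-_\kb=\sum_\jb m_{x_\jb,x_\kb}E_\jb$. Both the basis $E_\kb$ and these non-negative coefficients are given by Theorem \ref{t:MAIN}.
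\end{corollary}

\begin{proof}
By (\ref{e:EUM}), $P_{y,w}(1)=\sum_x(-1)^{l(w)-l(x)}\Eu_{y,x}\,m_{x,w}$. Take $w=x_\kb$. Then $IC(X_w)$ is pulled back from the partial flag variety of type $W_b$, so only those $x$ that are longest in $xW_b$ occur. Suppose that $\sigma x<x$ for a simple reflection $\sigma\in W_a$. Then $X_x$ is stable under the corresponding minimal parabolic subgroup, so $\Eu_{\sigma y,x}=\Eu_{y,x}$ and the alternating sum over $W_a$ vanishes. The remaining $x$ are the $x_\jb$.
\end{proof}

\begin{remark}{\rm
(i) Every nilpotent orbit closure for a cyclic quiver is an open subset of a Schubert variety in a partial affine flag variety, compatibly with the stratifications \cite[\S11]{L}. So Theorem \ref{t:MAIN} also gives the characteristic cycles of the perverse sheaves that form the canonical basis of the Hall algebra of the cyclic quiver.

(ii) The characteristic cycle of a standard sheaf does not depend on the field of coefficients, and that of a perverse sheaf is effective over every field (cf.\ \cite{VW}). So the sum in Theorem \ref{t:MAIN} bounds the multiplicity of $IC(X_x)$ in the standard sheaf of $w$ in all characteristics at once.}
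\end{remark}

\section{Examples}

In the examples below $d\leq1$ and $p_x$ vanishes on the support of $d$. Hence only $\la=1^d$ occurs, the $F_i$ are homogeneous of degree zero, and $c_{x,w}$ is the number of proper solutions of $F(1,\zeta)=f$ for general constants $f$.

\begin{example}{\rm
Let $x$ be the identity, and let $w$ exchange $1$ and $2$. There is one part, of colour $(2,1)$, with $\theta_1=\ep$, $B_{1\bar1}=1$ and $B_{1\bar2}=-1$. The only admissible forest joins it to $\bar1$, so $c_{x,w}=1$.}\finex
\end{example}

\begin{example}{\rm
Let $r=4$, $x=1324$ and $w=3412$. The support of $d$ consists of $(2,1)$, $(2,2)$, $(3,1)$, $(3,2)$, $(3,3)$, $(4,2)$ and $(4,3)$. The equation at $(2,1)$ fixes the ratios of the differences among $\zeta_{21},\zeta_{22},\zeta_{31}$. The equations at $(2,2)$ and $(3,1)$ then make $\zeta_{32}-\zeta_{22}$ and $\zeta_{32}-\zeta_{31}$ fixed multiples of $\zeta_{32}-a_3$ and $\zeta_{32}-a_1$. The last three colours behave in the same way. The equation at $(3,2)$ becomes
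\[
(\zeta_{32}-a_1)(\zeta_{32}-a_2)={\rm const}\cdot(\zeta_{32}-a_3)(\zeta_{32}-a_4).
\]
So $c_{x,w}=2$. This equals the composition multiplicity, as it must, since the cycles of the intersection cohomology sheaves are irreducible for $GL_4$.}\finex
\end{example}

\begin{example}{\rm
Let $r=2$, $(x(1),x(2))=(2,1)$ and $(w(1),w(2))=(4,-1)$. The support of $d$ consists of the colours $(0,j)$ with $-3\leq j\leq1$ and $(1,j)$ with $-1\leq j\leq1$. The system keeps its form if we eliminate a variable whose own equation is linear, or exchange a variable whose own equation is quadratic for the other root. We perform the following steps in order:
\begin{itemize}
\item exchange $(0,-3)$ and $(0,1)$, then eliminate $(1,0)$;
\item exchange $(0,-2)$ and $(1,1)$, then eliminate $(0,-3)$ and $(0,1)$;
\item exchange $(0,0)$, then eliminate $(1,-1)$ and $(1,1)$.
\end{itemize}
Three equations remain, with general constants $f_1,f_2,f_3$:
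\begin{align*}
(\xi_1-\xi_2)(\xi_1-\xi_3)&=f_1(\xi_1-a_1)(\xi_1-a_2),\\
(\xi_2-\xi_3)(\xi_2-a_1)&=f_2(\xi_2-\xi_1)(\xi_2-a_2),\\
(\xi_3-a_1)(\xi_3-a_2)&=f_3(\xi_3-\xi_1)(\xi_3-\xi_2).
\end{align*}
Of their eight solutions, three have a variable equal to $a_1$ and three have a variable equal to $a_2$. So $c_{x,w}=2$, and (\ref{e:EUM}) gives $m_{x,w}=1$, although every Kazhdan--Lusztig polynomial for $r=2$ equals $1$. This agrees with the geometry: the slice to $C_x$ in $X_w$ is the two-dimensional quadric cone.}\finex
\end{example}

\end{document}
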